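\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\AC}{\mathsf{AC}^1}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\PP}{\mathsf{P}}

\title{A parallel algorithm for non-cooperative self-assembly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that directed non-cooperative tile assembly in the plane can be
predicted much faster than it grows. Specifically, given any tile set, any seed
and any finite region, $\AC$ circuits decide whether the system is directed at
temperature~1, and output its terminal assembly if it is. Only polynomial-time
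algorithms were known. Unless $\PP=\NC$, these systems therefore cannot evaluate
Boolean circuits efficiently, even with a tile set and a seed designed for each
input. With cooperation, or with a second layer of tiles, the same problem is
$\PP$-complete.

The difficulty is that a path can obtain information by colliding with its own
past. We show that the collisions on one side of a path are nested like
parentheses, except where the path spirals, and that each spiral can be computed
from the other side.

Earlier limitations of the model rest on pumping, and need tile types to repeat.
Ours does not. We also show that collisions are a real computational resource:
prediction is at least as hard as the Tree Evaluation problem.
\end{abstract}

\section{Introduction}

One way to ask whether a physical process computes is to ask whether its outcome
can be found without replaying its history. If the process can evaluate arbitrary
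circuits, no general shortcut is expected: predicting it is $\PP$-complete. If
its outcome can instead be found in polylogarithmic parallel time, then no
inherently sequential computation is hidden in it, however intricate its growth
may look.

We study this question for Winfree's abstract Tile Assembly
Model~\cite{Winfree}, a model of crystals made of DNA. Square tiles carry a glue
on each side. Starting from a \emph{seed}, they attach one at a time, in any
order, wherever the total strength of their matching glues reaches a threshold
called the \emph{temperature}. Neighbouring tiles are allowed to mismatch. A
system is \emph{directed} if every order of attachment leads to the same
terminal assembly, which is then the result of the computation.

\paragraph{Temperature 1}
At temperature~2, a tile can wait for two neighbours and combine their values.
Directed systems then simulate Turing machines~\cite{Winfree,RW}, and four tile
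types suffice to evaluate any circuit drawn by a disconnected seed~\cite{CSW}. At
temperature~1, also called \emph{non-cooperative} assembly, a single matching
glue is enough, and a tile can only prevent something by being in the way. Cook,
Fu and Schweller~\cite{CFS} showed that this suffices to simulate Turing machines
deterministically, with polynomial overhead, if two layers of tiles are
available. Prediction is $\PP$-complete in all these settings. The power of
temperature~1 in a single layer has been under investigation since the work of
Rothemund and Winfree~\cite{RW}.

\paragraph{Relation to other works}
The known limitations concern growth that is large compared to the tile set and
the seed. Long paths can be pumped or blocked~\cite{MR13,MRW}, directed terminal
assemblies are semilinear~\cite{DPS,MR21}, and the finite ones have linear
width~\cite{IR}. These theorems leave open what can be computed \emph{within}
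their bounds. For instance, one may devote separate tile types to every position,
so that nothing repeats, or supply a circuit as a maze-shaped seed. For such
systems, the best upper bound on prediction that we know of is polynomial time,
by direct simulation. Adleman et al.~\cite{Adleman} and Doty~\cite{Doty} show how
to verify that a \emph{given} assembly is the unique terminal one. We use their
criterion in our last step.

Three other ingredients come from earlier work. Comparing paths by the side on
which they turn off each other, and bounding their collisions with Jordan curves,
is a technique of Meunier and Regnault~\cite{MR13} and of Meunier and
Woods~\cite{MW}. Splitting a nested structure into pieces with one gap is the
classical method for recognizing context-free languages in
parallel~\cite{Ruzzo}. Reading a bit with two paths, one of which is blocked, is
due to~\cite{CFS}.

\subsection{Main result}

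A system $(T,\sigma,R)$ consists of a tile set $T$, a seed $\sigma$ which need
not be connected, and a finite set $R\subset\mathbb Z^2$, given as a list, in
which tiles may attach. The class $\AC$ consists of the problems solved by
logspace-uniform circuits of polynomial size, logarithmic depth and unbounded
fan-in. It is contained in $\NC^2$ and in deterministic space $O(\log^2 n)$.

\begin{theorem}\label{thm:main}
Given a temperature~1 system $(T,\sigma,R)$, one can decide in $\AC$ whether it
is directed and, if it is, compute its terminal assembly.
\end{theorem}

Hence no $\NC$ procedure can translate a circuit and its input into a directed
temperature~1 system whose terminal assembly displays the output, unless
$\PP=\NC$. For finite assemblies, the region need not be given.

\begin{corollary}\label{cor:finite}
Given a temperature~1 system on the whole plane, with a connected seed, one can
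decide in $\AC$ whether it is directed with a finite terminal assembly and, if
so, compute this assembly.
\end{corollary}

One might expect prediction at temperature~1 to be plain graph reachability. Our
second theorem is evidence that it is harder. Tree Evaluation~\cite{TEP}, defined
in Section~\ref{sec:lower}, can be solved in space
$O(\log n\log\log n)$~\cite{CM}, but is not known to be in logarithmic space.

\begin{theorem}\label{thm:lower}
Tree Evaluation reduces in logarithmic space to deciding whether a given position
is occupied in the terminal assembly of a directed temperature~1 system. This
holds with a one-tile seed and a finite terminal assembly.
\end{theorem}

We leave open the exact complexity between these two bounds, and whether a
terminal assembly of a system that is not directed can be found in $\NC$.

\section{Definitions and basic properties}\label{sec:defs}

\subsection{The abstract Tile Assembly Model}

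A \emph{tile type} has a glue, that is, a label and a nonnegative integer
strength, on each of its four sides. A \emph{tile} is a tile type together with a
position in $\mathbb Z^2$. Two tiles \emph{bind} if their positions are adjacent
and their abutting glues are equal and of positive strength. Two tiles
\emph{conflict} if they are different and have the same position. The seed
$\sigma$ is a finite set of tiles without conflicts, with positions in $R$. At
temperature~1, a tile may attach at an empty position of $R$ if it binds to a
tile already present. An assembly obtained in this way is \emph{terminal} if no
further tile can attach. The system is \emph{directed} if it has only one
terminal assembly.

A tile is \emph{producible} if it appears in some assembly obtained from
$\sigma$. Equivalently, it ends a sequence of tiles at distinct positions of $R$,
each binding to the next, whose first tile is in $\sigma$ and whose other tiles
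avoid the positions of $\sigma$.

A system is directed if and only if no two producible tiles conflict. Indeed, two
conflicting producible tiles belong to different terminal assemblies. If there is
no conflict, induction along the sequences above shows that every terminal
assembly contains every producible tile.

\subsection{Real tiles and ghosts}

An \emph{instance} $(H,s)$ is a finite undirected graph $H$ together with a
vertex $s$, its \emph{root}. The vertices are tiles, and every edge joins tiles
at adjacent positions. The root has degree one and conflicts with no vertex. We
write $n$ for the number of vertices. Since $H$ may have many vertices at each
position, it is not planar in general.

A path or a subgraph of $H$ is \emph{consistent} if its vertices have pairwise
distinct positions. A vertex is \emph{real} if it lies on a consistent path from
$s$, and is a \emph{ghost} otherwise. The instance is \emph{coherent} if no two
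real vertices conflict. For a set $X$ of vertices, $H_X$ is the graph obtained by
deleting every vertex that conflicts with a vertex of $X$.

In the rest of this section, $(H,s)$ is coherent. Its \emph{real graph} $\Gamma$
is the subgraph induced by the real vertices. It is connected, all its paths are
consistent, and the positions draw it without crossings in the grid. We view this
drawing on the sphere.

A vertex $a$ \emph{dominates} a real vertex $u\neq a$ if every path of $\Gamma$
from $s$ to $u$ contains $a$. We use two standard facts.
\begin{description}
\item[(D1)] The dominators of $u$ occur in the same order on all paths from $s$
to $u$. Each of them is dominated exactly by the preceding ones.
\item[(D2)] If $u$ lies on a path of $\Gamma$ from $s$ to $y$, every dominator of
$u$ dominates $y$. Otherwise we could reach $y$ without visiting that dominator,
and then walk back to $u$.
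\end{description}

\begin{lemma}\label{lem:ghost}
If a consistent path from a real vertex $u$ contains a ghost, then its first
ghost conflicts with a dominator of $u$.
\end{lemma}
\begin{proof}
Let $g$ be the first ghost, and let $Q$ be the part of the path before $g$,
ending at $w$. Let $S$ be any path of $\Gamma$ from $s$ to $u$. Then $S\cup Q$
contains a path from $s$ to $w$. As $g$ is a ghost, this path followed by $g$ is
not consistent, so it contains a real vertex $a$ at the position of $g$. The
given path is consistent, so $a\notin Q$. Hence $a\in S$ and $a\neq u$. By
coherence, $a$ does not depend on $S$.
\end{proof}

\subsection{Collisions}\label{sec:collisions}

When a path has just made a step, we order its possible next vertices by
direction: left, straight, right, back. Ties are broken by a fixed order on tile
types. Comparing two paths at their first difference, we can then speak of the
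\emph{leftmost} one. Exchanging left and right gives the \emph{rightmost} one.

Since $s$ has degree one, it lies on a single face of $\Gamma$. A real vertex is
\emph{exposed} if it lies on the boundary of this face. Equivalently, no cycle of
$\Gamma$ has this vertex and $s$ strictly on different sides.

Fix an exposed vertex $y\neq s$. Let $P=P_0\ldots P_m$ be the leftmost path of
$\Gamma$ from $s$ to $y$, and $P'=P'_0\ldots P'_{m'}$ the rightmost one. For the
analysis only, extend both by a short segment $yy^+$, drawn in the face of $s$
and inside a unit square of the grid. Each of $P_1,\ldots,P_m$ now has a left
side and a right side with respect to $P$.

\begin{definition}
A \emph{left collision} is a consistent path of $H$ such that:
\begin{itemize}
\item it starts at a vertex $P_k$ with $0<k<m$, and leaves $P$ on the left;
\item its inner vertices, if any, are real and not on $P$;
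\item its last vertex has the position of a vertex $P_a$, called its
\emph{target}.
\end{itemize}
We refer to it as a collision $(a,k)$. \emph{Right collisions} are defined in the
same way, leaving $P'$ on the right.
\end{definition}

The next lemma also holds with left and right, and $P$ and $P'$, exchanged.

\begin{lemma}\label{lem:noreturn}
\leavevmode
\begin{enumerate}
\item No path of $\Gamma$ leaves a vertex of $P$ on the left and reaches another
vertex of $P$.
\item The last vertex of a left collision $(a,k)$ is a ghost, and its target
dominates $P_k$ and $y$. In particular $a<k$, and the target lies on $P'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a path $Q$ of $\Gamma$ leaves $P_k$ on the left and first returns to
$P$ at $P_j$. We have $j\neq0$, since $s$ has degree one. If $j>k$, then $Q$
yields a path from $s$ to $y$ to the left of $P$, which is impossible. If $j<k$
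and $Q$ arrives on the left of $P$, the same argument applies to the reverse of
$Q$.

In the remaining case, $j<k$ and $Q$ arrives on the right. Orient the cycle
formed by $P_j\ldots P_k$ and $Q$ in the direction of $P$. The part of $P$ before
$P_j$ is on its left, and the part after $P_k$ is on its right. This cycle
separates $s$ from $y^+$, although they lie on a common face. This proves~(1).

By~(1), the last vertex of a collision is not real. The rest of~(2) follows from
Lemma~\ref{lem:ghost} and (D2).
\end{proof}

\subsection{Cutting the plane with two paths}

Draw a simple polygonal arc $\gamma$ from $y^+$ to $s$ in the face of $s$,
avoiding the segment $yy^+$. Let $U$ be the open region on the left of the closed
curve formed by $P$, $yy^+$ and $\gamma$. Let $U'$ be the open region on the
right of the closed curve formed by $P'$, $yy^+$ and $\gamma$.

By Lemma~\ref{lem:noreturn}(1), $P'$ does not enter $U$, and likewise $P$ does
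not enter $U'$. Thus $U$ is connected, misses the second curve, and lies on the
left of $\gamma$. It is therefore disjoint from $U'$.

Glue the closures of $U$ and $U'$ along $\gamma$ only. The result is a disc
$\Delta$, whose boundary consists of two halves from $s$ to $y^+$. One is the
left side of $P$, and the other is the right side of $P'$. A vertex common to $P$
and $P'$, other than $s$, gives a point on each half.

The inner vertices of a left collision are in $U$. By
Lemma~\ref{lem:noreturn}(1), its last step uses a grid edge that is not an edge
of $\Gamma$. This step may cross $\gamma$, but meets $P\cup P'$ only at its ends.
Hence a left collision is an arc of $\Delta$ joining two boundary points, and so
is a right collision. We call a collision \emph{near} if both its ends are on the
same half of the boundary, and \emph{wrapping} otherwise.

\begin{lemma}\label{lem:cross}
Let $(a,k)$ and $(a',k')$ be left collisions, where $k<k'$ and the second one is
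near.
\begin{enumerate}
\item If the first one is near, we do not have $a<a'<k$.
\item If the first one is wrapping, then $a'\geq k$.
\end{enumerate}
The same holds for right collisions. Moreover:
\begin{enumerate}\setcounter{enumi}{2}
\item Suppose that a wrapping left collision starts at $P_k$ and has target $x$,
and that a wrapping right collision starts at $P'_l$ and has target $z$. If $x$
is strictly before $P'_l$ on $P'$, then $z$ is not strictly before $P_k$ on $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider two collisions that start at different boundary points of $\Delta$. They
share no inner vertex. If they are on the same side, this is by
Lemma~\ref{lem:noreturn}(1), and otherwise it is because $U\cap U'=\emptyset$.
If they shared a grid edge, both would therefore consist of that edge alone,
traversed in opposite directions. Each end of the edge would then dominate the
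other, which is impossible.

The two arcs thus have disjoint interiors, so their ends do not alternate around
the boundary of $\Delta$. Each of the three excluded configurations is such an
alternation.
\end{proof}

\section{Roadmap of this paper}

Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and can be read
independently. The remaining sections compute the real vertices of a coherent
instance.

\subsection{Choosing one path out of exponentially many}

The obvious plan is to double the length of paths at each round, keeping one
consistent path for each pair of endpoints. It fails because the path we keep may
run through a position used earlier in the assembly, and so contain ghosts. In
Section~\ref{sec:sweep} we keep the \emph{leftmost} path, and allow it one gap.
This is the right choice whenever the piece under consideration contains the
targets of all its left collisions. If the collisions are nested, there are
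enough such pieces to finish in $O(\log n)$ rounds.

\subsection{Spirals}

Wrapping collisions need not be nested: in a spiral, each turn collides with the
previous one all along its length. However, wrapping collisions from the left and
from the right never overlap. In Section~\ref{sec:spirals} we compute each spiral
from its other side, and use the result to delete the offending ghosts. This
gives all exposed vertices.

\subsection{Concluding the proof}

To reach a vertex that is not exposed, a path must cross a cycle of $\Gamma$.
Such a cycle cuts the path off from its distant past. Section~\ref{sec:cycles}
shows that growth beyond it is a new instance, specified by only three tiles.
Section~\ref{sec:conclusion} solves all these instances at once and joins the
results.

\section{The algorithm in two drawings}

Figure~\ref{fig:disc} shows the constraints of Lemma~\ref{lem:cross}, and
Figure~\ref{fig:piece} shows the pieces of $P$ that the algorithm stores.

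\begin{figure}[!ht]
\centering
\begin{tikzpicture}[scale=.8]
\draw[thick] (0,0) node[left]{$s$}--(1,1)--(13,1)--(14,0) node[right]{$y^+$}
  --(13,-1)--(1,-1)--cycle;
\draw[dashed] (0,0)--(14,0);
\node[above] at (12.6,0) {$\gamma$};
\node[above] at (7,1) {left side of $P$};
\node[below] at (7,-1) {right side of $P'$};
\draw[->] (3.8,1) to[bend left=55] (1.5,1);
\draw[->] (3.2,1) to[bend left=55] (2.1,1);
\draw[->] (7.5,-1) to[bend right=55] (5.7,-1);
\draw[->,very thick] (5,1)--(3,-1);
\draw[->,very thick] (6.3,1)--(4.4,-1);
\draw[->,very thick] (10,-1)--(8,1);
\draw[->,very thick] (11.3,-1)--(9.4,1);
\end{tikzpicture}
\caption{The disc $\Delta$. Near collisions are thin and wrapping collisions are
thick. Wrapping collisions from opposite sides lean in opposite directions, so
they cannot overlap without crossing.}
\label{fig:disc}
\end{figure}

\begin{figure}[!ht]
\centering
\begin{tikzpicture}[scale=.8]
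\draw (0,0)--(12,0);
\draw[line width=2.5pt] (1,0)--(4,0) (8,0)--(11,0);
\foreach \x/\t in {1/a,4/b,8/c,11/d} \node[below] at (\x,-.1) {$\t$};
\draw[->] (10,0) to[bend right=40] (2,0);
\draw[->] (9,0) to[bend right=40] (3,0);
\draw[->] (7.3,0) to[bend right=50] (6.2,0);
\draw[->] (5.8,0) to[bend right=50] (4.7,0);
\end{tikzpicture}
\caption{The bold part of $P$ contains the targets of its own left collisions. It
can be identified without knowing what happens in the gap.}
\label{fig:piece}
\end{figure}

\section{Collisions carry information}\label{sec:lower}

An input of Tree Evaluation is a complete binary tree of height $h$, with a value
in $\{0,1\}^\ell$ at each leaf and the table of a function
$f_v:\{0,1\}^\ell\times\{0,1\}^\ell\to\{0,1\}^\ell$ at each inner node $v$. The
value of $v$ is $f_v$ applied to the values of its children. The question is
whether the first bit of the value of the root is~$1$.

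\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Every glue label is a pair made of an oriented edge of the grid and a
\emph{state} of at most $2\ell$ bits. Every tile type other than the seed has one
\emph{input} glue, oriented into the tile, and its other nonzero glues are
oriented out of it. No two types have the same input glue. A tile therefore
always attaches by its input glue, at its intended position. We can thus describe
the tile set by paths that carry a state and may fork.

For each node $v$ we build a module. Up to translation, it occupies part of a
rectangle $[0,w]\times[-r,r]$, is entered at $(0,0)$ from the west with the empty
state, and is left at $(w,0)$ to the east with the value of $v$. The module of a
leaf is a single tile.

For an inner node $v$, put the module of the second child in
$[0,w]\times[-r,r]$, and that of the first child so that its last tile is at
$(-5,0)$. Let $e=w+4\ell+2$, and $q_i=w+4i-2$ for $1\leq i\leq\ell$.

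\emph{Writing.} A path carrying the value $x$ of the first child follows the
polygonal line through
\begin{gather*}
(-4,0),\ (-4,r+5),\ (e,r+5),\ (e,2),\ (w+1,2),\ (w+1,r+3),\ (-2,r+3),\\
(-2,-r-5),\ (e,-r-5),\ (e,-2),\ (w+1,-2),\ (w+1,-r-3),\ (-1,-r-3),\ (-1,0).
\end{gather*}
If $x_i=0$, it replaces its step from $(q_i+2,2)$ to $(q_i+1,2)$ by a detour
through $(q_i+2,1)$ and $(q_i+1,1)$. If $x_i=1$, it makes the mirror detour
between rows $-2$ and $-1$ instead. The path does not intersect itself or the two
modules. It then forgets $x$ and enters the second module.

\emph{Reading.} The path leaving the second module carries its value $x'$ east
along row~$0$. At $(q_i,0)$ it forks. One branch goes up to row~$1$ and the other
down to row~$-1$. Each runs east to column $q_i+3$, returns to row~$0$ and goes
on east. The upper branch appends $1$ to the state, and the lower one appends
$0$.

The writing path is complete before the reading starts, and its detour stops
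exactly one branch, after a single tile. The surviving branch appends $x_i$. At
$(e,0)$ the path thus knows both $x$ and $x'$, and leaves with state $f_v(x,x')$.

No two producible tiles conflict, so the system is directed. The seed is a tile
that enters the module of the root, and one last tile attaches after this module
exactly when the first bit of the state is~$1$. The construction has width
$O(2^h\ell)$, height $O(h)$, and $O(4^\ell)$ tile types per position. These
numbers are polynomial in the input size, and the tile types can be listed in
logarithmic space.
\end{proof}

\section{Our sweeping algorithm}\label{sec:sweep}

\subsection{The algorithm itself}

Let $G$ be a subgraph of $H$. A \emph{fragment} of $G$ consists of integers
$0\leq a\leq b\leq c\leq d\leq n$ and a map $f$ from $[a,b]\cup[c,d]$ to the
vertices of $G$. Its values must have pairwise distinct positions, and its
restrictions to $[a,b]$ and to $[c,d]$ must be paths of $G$. Its \emph{weight} is
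$(b-a)+(d-c)$. An index $t$ is \emph{inner} if $a<t<b$ or $c<t<d$. A single
interval $[a,d]$ is represented by $(a,d,d,d)$.

The \emph{key} of a fragment consists of $(a,b,c,d)$ and, for each of its two
paths, the first vertex, the second vertex if there is one, and the last vertex.
There are polynomially many keys. If two fragments with the same key first differ
at index $t+1$, then $t$ is inner, and they agree at $t-1$ and $t$. We compare
them by their turns at $t$, as in Section~\ref{sec:collisions}. This is a total
order on the fragments with a given key.

A \emph{left sweep} of $G$ starts from a list containing all fragments of weight
at most one, and possibly others. It performs $2\lceil\log_2 n\rceil+1$ rounds of
the following kind.
\begin{enumerate}
\item Take every choice of at most three fragments of the list that agree on
their common indices. Form every fragment that is a restriction of their union.
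\item For each key, keep only the leftmost fragment so formed.
\end{enumerate}
The output is the final list. A \emph{right sweep} keeps rightmost fragments
instead.

\subsection{Nested intervals are found by the algorithm}

We keep the notation of Section~\ref{sec:collisions}, and assume that $G$
contains $\Gamma$. By a collision of $G$ we mean a collision contained in $G$.
The results below also hold for $P'$ and right sweeps.

A quadruple $(a,b,c,d)$ with $d\leq m$ is \emph{safe} in $G$ if every left
collision $(a',t)$ of $G$ with $t$ inner satisfies $a'\in[a,b]\cup[c,d]$.

\begin{lemma}\label{lem:safe}
The restriction of $P$ to a safe quadruple is the leftmost fragment of $G$ with
its key. Once formed, it therefore stays in the list.
\end{lemma}
\begin{proof}
Suppose that $f$ has the same key and is further left, with a first difference at
index $t+1$. If $f(t+1)$ had the position of $P_{t+1}$, then
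$P_0\ldots P_tf(t+1)$ would be consistent, and coherence would give
$f(t+1)=P_{t+1}$. Hence $f$ leaves $P_t$ on the left.

The path of $f$ through index $t$ ends on $P$. So there is a least $u>t$ on this
path such that $f(u)$ has the position of a vertex $P_{a'}$. The path
$P_0\ldots P_tf(t+1)\ldots f(u-1)$ is consistent, so its vertices are real. Thus
$f(t)\ldots f(u)$ is a left collision $(a',t)$ of $G$.

By Lemma~\ref{lem:noreturn} we have $a'<t$, and by safety $a'$ is an index of
$f$. Hence $f(a')=P_{a'}$, which has the same position as $f(u)$. This
contradicts the definition of a fragment.
\end{proof}

An interval $[i,j]$ with $0\leq i<j\leq m$ is \emph{nested} in $G$ if the left
collisions $(a,k)$ of $G$ with $i<k<j$ all have $a\geq i$, and no two of them
satisfy $a<a'<k<k'$.

\begin{lemma}\label{lem:nested}
If $[i,j]$ is nested in $G$, then the output of a left sweep of $G$ contains
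$P_i\ldots P_j$.
\end{lemma}
\begin{proof}
The collisions in question give intervals $[a,k]\subseteq[i,j]$, any two of which
are comparable by inclusion or have disjoint interiors. Complete this family to a
binary tree of intervals. Its root is $[i,j]$, its leaves have length one, and
each other node is split into two children sharing an endpoint.

A \emph{piece} is either a node, or a difference $A-B=(a,b,c,d)$ of nodes
$A=[a,d]\supseteq B=[b,c]$. Every piece is safe. Indeed, if $t$ is inner and
$(a',t)$ is a collision, then $[a',t]$ is a node. Having $a'<a$ would make it
overlap $A$ without inclusion, and having $b<a'<c$ would make it overlap $B$
without inclusion.

Say that a piece is \emph{present} if the list contains the restriction of $P$ to
it. By Lemma~\ref{lem:safe}, a piece covered by three present pieces is present
after one more round, and remains so. Initially, all pieces of weight at most one
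are present. Suppose that all pieces of weight at most $z$ are present.

Let $A$ be a node with weight in $(z,2z]$. Choose a minimal node $C\subseteq A$
of weight greater than $z$. Then $A-C$ and the two children of $C$ have weight at
most $z$, and they cover $A$. So $A$ is present after one round.

Now let $A-B$ have weight in $(z,2z]$. Let $C$ be the smallest node between $B$
and $A$ such that $C-B$ has weight greater than $z$. Let $C_1\supseteq B$ and
$C_2$ be its children. Then $A-C$ and $C_1-B$ have weight at most $z$, and $C_2$
is a node of weight at most $2z$. These three pieces cover $A-B$, which is
therefore present after a second round.

The bound $z$ doubles every two rounds, and the root has weight less than $n$.
\end{proof}

\section{Unwinding spirals}\label{sec:spirals}

This section computes all exposed vertices, with three stages of sweeps.

\begin{enumerate}
\item Run a right sweep of $H$.
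\item For each fragment in its output, with vertex set $X$, run a left sweep of
$H_X$. These sweeps run in parallel.
\item Run a left sweep of $H$, starting from all the outputs of stage~2.
\end{enumerate}
Let $W$ consist of $s$ and the last vertices of those final fragments that are
single paths starting at $s$. These paths are consistent, so all vertices of $W$
are real.

To analyse these stages, call $t\in[0,m]$ a \emph{breakpoint} if no left
collision $(a,k)$ of $H$ has $a<t<k$. Both $0$ and $m$ are breakpoints.

\begin{lemma}\label{lem:spiral}
Let $t<t'$ be consecutive breakpoints. The output of stage~1 contains a subpath
of $P'$ on which lie the targets of all wrapping left collisions $(a,k)$ with
$t<k\leq t'$.
\end{lemma}
\begin{proof}
Cut $P'$ at the starting vertices of all wrapping right collisions. Only near
right collisions start strictly inside one of the resulting parts. By
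Lemma~\ref{lem:cross}(2) their targets stay in that part, and by
Lemma~\ref{lem:cross}(1) the part is nested. Each part is thus output in stage~1,
by Lemma~\ref{lem:nested}.

Suppose that no part contains all the targets in the statement. Then there is a
wrapping right collision, starting at some $P'_l$, such that some of these
targets are strictly before $P'_l$ on $P'$ and some are not. Call the
corresponding left collisions \emph{early} and \emph{late}. The target of this
right collision dominates $y$, so it is a vertex $P_j$.

An early collision $(a,k)$ has $k\leq j$, by Lemma~\ref{lem:cross}(3). The target
of a late collision $(a',k')$ comes after $P_j$ on $P'$. Both vertices dominate
$y$, so (D1) gives $a'>j$.

Let $\kappa$ be the largest starting index of an early collision. Since a late
collision exists, $t<\kappa\leq j<t'$. Consider any left collision $(a',k')$ with
$k'>\kappa$.
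\begin{itemize}
\item If it is near, then $a'\geq\kappa$ by Lemma~\ref{lem:cross}(2).
\item If it is wrapping and $k'\leq t'$, then it is late, so $a'>j\geq\kappa$.
\item If $k'>t'$, then $a'\geq t'$ because $t'$ is a breakpoint.
\end{itemize}
Hence $\kappa$ is a breakpoint strictly between $t$ and $t'$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:exposed}
If $(H,s)$ is coherent, then $W$ contains every exposed vertex.
\end{lemma}
\begin{proof}
Let $y\neq s$ be exposed, and let $t<t'$ be consecutive breakpoints of its
leftmost path $P$. Let $X$ be the vertex set of the subpath given by
Lemma~\ref{lem:spiral}. Its vertices are real, so $H_X$ contains $\Gamma$.

A wrapping left collision $(a,k)$ with $t<k<t'$ ends with a ghost that conflicts
with a vertex of $X$, so it is not a collision of $H_X$. The remaining left
collisions with $t<k<t'$ are near, and have $a\geq t$. By
Lemma~\ref{lem:cross}(1), $[t,t']$ is nested in $H_X$. So stage~2 outputs
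$P_t\ldots P_{t'}$.

Now let $0=t_0<\dots<t_r=m$ be all the breakpoints. Every interval $[t_i,t_j]$ is
safe in $H$. By Lemma~\ref{lem:safe} and induction, after $q$ rounds of stage~3
the list contains $P_{t_i}\ldots P_{t_j}$ whenever $0<j-i\leq2^q$. At the end it
contains $P$, so $y\in W$.
\end{proof}

\section{Crossing cycles}\label{sec:cycles}

So far we have only followed the face of the root. We now extend the computation
away from this face, and show that what remains is made of smaller instances.

\subsection{Joining witnesses}

A \emph{start} is a pair $(G,u)$, where $G$ is a subgraph of $H$ and $u$ is a
vertex of $G$. A \emph{witness from $(G,u)$ to $v$} is a connected consistent
subgraph of $G$ containing $u$ and $v$.

The \emph{joining procedure} takes a family of starts and a list of connected
consistent subgraphs of $H$. It performs $\lceil\log_2 n\rceil+1$ rounds. Each
round forms all unions of two listed subgraphs, possibly equal, that share a
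vertex. For each start and each vertex $v$, it keeps the first of these unions
that is a witness from that start to $v$, if there is one.

\begin{lemma}\label{lem:join}
Let $(H,s)$ be coherent, let $(G_0,u_0),\ldots,(G_{r-1},u_{r-1})$ be starts of
the family, with $1\leq r\leq n$, and let $u_r$ be a vertex. Suppose that, for
each $i<r$:
\begin{enumerate}
\item every witness from $(G_i,u_i)$ has only real vertices, and is contained in
each of $G_0,\ldots,G_i$;
\item the initial list contains a witness from $(G_i,u_i)$ to $u_{i+1}$.
\end{enumerate}
Then the final list contains a witness from $(G_0,u_0)$ to $u_r$.
\end{lemma}
\begin{proof}
Let $i<j<k$. Take any witness from $(G_i,u_i)$ to $u_j$ and any witness from
$(G_j,u_j)$ to $u_k$. Their union is connected and contained in $G_i$. Its
vertices are real, so it is consistent. It is therefore a witness from
$(G_i,u_i)$ to $u_k$. By induction, after $q$ rounds the list contains such a
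witness whenever $0<k-i\leq2^q$.
\end{proof}

Call a real vertex \emph{covered} if all its dominators are exposed.

\begin{lemma}\label{lem:covered}
Let $(H,s)$ be coherent, and let $W$ be computed as in
Section~\ref{sec:spirals}. Run the joining procedure with all the starts
$(H_W,u)$, and with the edges of $H_W$ as its initial list. Its output contains a
witness from $(H,s)$ to every covered vertex.
\end{lemma}
\begin{proof}
Let $y$ be covered, and let $u_0\ldots u_r$ be a path of $\Gamma$ from $s$ to
$y$. We may assume $y\neq s$, since the neighbour of $s$ is covered and any
witness to it contains $s$. The path lies in $H_W$, because $W$ is real. By (D2)
every $u_i$ is covered, so its dominators belong to $W$ by
Lemma~\ref{lem:exposed}.

No vertex of $H_W$ conflicts with these dominators. By Lemma~\ref{lem:ghost},
every consistent path of $H_W$ from $u_i$ is thus real, and so is every witness
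from $(H_W,u_i)$. Lemma~\ref{lem:join} applies.
\end{proof}

\subsection{Sealed instances}

Let $c'z$ be an edge of $H$, and $c$ a vertex whose position differs from those
of $c'$ and $z$. Define $H[c,c',z]$ by deleting all vertices at the positions of
$c$ and $c'$ except $c'$ itself, and all edges at $c'$ except $c'z$. With root
$c'$, this is an instance. There are at most $n^3$ of them.

\begin{definition}
Let $(H,s)$ be coherent. The instance $H[c,c',z]$ is \emph{sealed} if $c$, $c'$
and $z$ are real, and the component $Z$ of $z$ in $\Gamma-c'$ satisfies the
following conditions:
\begin{itemize}
\item it contains neither $s$ nor $c$;
\item none of its positions is adjacent to the position of a dominator of $c'$
other than $c$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:sealed}
A sealed instance is coherent. Its real graph consists of $Z$ and the edge $c'z$.
\end{lemma}
\begin{proof}
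Consider a consistent path of $H[c,c',z]$ from $c'$. After its first step, and as
long as its vertices are real in $H$, it stays in $Z$. By Lemma~\ref{lem:ghost},
a first ghost would have the position of a dominator of $c'$. This dominator is
not $c$, whose position has been deleted, and no other dominator is adjacent to
$Z$. So the path contains no ghost of $H$. Conversely, all of $Z$ survives in
$H[c,c',z]$, and is reachable from $c'$ through $z$.
\end{proof}

\begin{lemma}\label{lem:next}
Let $(H,s)$ be coherent. Let $(G,r)$ be either $(H,s)$ or a sealed instance, with
real graph $\Lambda$. If $y\in\Lambda$ is not covered in $(G,r)$, there is a
sealed instance whose root is covered in $(G,r)$, and whose real graph contains
$y$ and is a proper subgraph of $\Lambda$.
\end{lemma}
\begin{proof}
Let $r=c_0,c_1,\ldots$ be the dominators of $y$ in $\Lambda$, in order. Let $Z_j$
be the component of $y$ in $\Lambda-c_j$. Say that $j$ is \emph{enclosed} if some
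cycle of $\Lambda$, disjoint from $Z_j$, separates $Z_j$ from $r$. Note that $r$
lies on no cycle of $\Lambda$, so $0$ is not enclosed.

If $c_j$ is not exposed in $\Lambda$, then $j$ is enclosed. Indeed, some cycle
avoiding $c_j$ separates it from $r$. This cycle lies in one component of
$\Lambda-c_j$. That component is not $Z_j$, since a path from $r$ to $c_j$ avoids
$Z_j$. So the connected set $Z_j\cup\{c_j\}$ is on one side of the cycle, and $r$
is on the other.

As $y$ is not covered, there is a least enclosed index $i\geq1$. Let $C$ be a
corresponding cycle. The vertices $c_0,\ldots,c_{i-1}$ are exposed, so $c_i$ is
covered in $(G,r)$ by (D1). Moreover $C$ meets $Z_{i-1}\supseteq Z_i$, since
otherwise $i-1$ would be enclosed. Hence
$C\subseteq Z_{i-1}\cup\{c_{i-1}\}$.

Let $z$ be a neighbour of $c_i$ in $Z_i$. We show that $H[c_{i-1},c_i,z]$ is
sealed. We use the fact that two adjacent positions cannot be strictly on
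different sides of a cycle of the grid.

First, $r$ is not adjacent to $Z_i$. By Lemma~\ref{lem:sealed}, every edge of
$\Gamma$ that meets $\Lambda-r$ without belonging to $\Lambda$ is incident to
$r$. Thus $Z_i$ is also a component of $\Gamma-c_i$. It contains neither $s$ nor
$c_{i-1}$.

Second, take a path $S$ of $\Gamma$ from $s$ to $r$ that avoids $\Lambda-r$. It
can be followed by any path of $\Lambda$ from $r$ to $c_i$. So every dominator of
$c_i$ in $\Gamma$ lies on $S$ or is among $c_0,\ldots,c_{i-1}$. The vertices of
$S$ are joined to $r$ by paths avoiding $C$. So are $c_0,\ldots,c_{i-2}$, because
$C\subseteq Z_{i-1}\cup\{c_{i-1}\}$. All these vertices are separated from $Z_i$
by $C$, and therefore none is adjacent to $Z_i$.

The instance is thus sealed. By Lemma~\ref{lem:sealed}, its real graph consists
of $Z_i$ and the edge $c_iz$. This is a subgraph of $\Lambda$ that contains $y$
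and not $r$.
\end{proof}

\section{Conclusion of the proof}\label{sec:conclusion}

The algorithm cannot tell which instances are sealed, and does not need to: it
processes all of them.

\begin{theorem}\label{thm:real}
There is an $\AC$ algorithm that, given any instance $(H,s)$, outputs a set of
real vertices. If the instance is coherent, it outputs all the real vertices.
\end{theorem}
\begin{proof}
Apply the algorithm of Lemma~\ref{lem:covered} to $(H,s)$ and to every instance
$H[c,c',z]$, in parallel. Then run the joining procedure, with these instances as
its starts and all the subgraphs just obtained as its initial list. Output the
vertices $v$ for which the final list contains a witness from $(H,s)$ to $v$.
Such a witness contains a consistent path from $s$ to $v$, so every output vertex
is real.

Suppose that $(H,s)$ is coherent, and let $y$ be real. Apply Lemma~\ref{lem:next}
repeatedly, starting from $(G_0,u_0)=(H,s)$. This gives instances
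$(G_0,u_0),\ldots,(G_{r-1},u_{r-1})$ with strictly decreasing real graphs, so
$r\leq n$. With $u_r=y$, each $u_{i+1}$ is covered in $(G_i,u_i)$.

These instances are coherent by Lemma~\ref{lem:sealed}. By
Lemma~\ref{lem:covered}, the initial list contains a witness from each
$(G_i,u_i)$ to $u_{i+1}$. Any witness from $(G_i,u_i)$ lies in the real graph of
that instance, and hence in the real graphs of all earlier ones. By
Lemma~\ref{lem:join}, $y$ is output.

It remains to bound the resources. The algorithm has five successive stages:
three of sweeps and two of joining. Each stage runs polynomially many procedures
in parallel, for $O(\log n)$ rounds. Store each fragment or subgraph as a table
of polynomially many bits, and each list as a table of these, indexed by keys or
by starts and vertices.

A round considers polynomially many candidates, each obtained from at most three
stored objects. Testing agreement, consistency or inclusion, comparing two
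fragments, and selecting a least candidate each take constant depth with
unbounded fan-in. Connectivity never needs to be tested, since we only unite
connected subgraphs that share a vertex. The whole algorithm is therefore a
uniform circuit of polynomial size and depth $O(\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a position \emph{free} if it is in $R$ and is not a position of $\sigma$.
For each seed tile $s$, and each tile $z$ at a free position that binds to $s$,
form an instance with root $s$. Its other vertices are all the tiles at free
positions. Its edges are $sz$ and all binding pairs of tiles at free positions.

A tile outside $\sigma$ is producible exactly when it is real in one of these
instances. If the system is directed, they are all coherent. Apply
Theorem~\ref{thm:real} to each, and let $\alpha$ be the union of $\sigma$ and the
outputs. All tiles of $\alpha$ are producible, and if the system is directed,
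$\alpha$ is its terminal assembly.

We now test directedness as in~\cite{Adleman,Doty}. Reject if $\alpha$ contains a
conflict. Otherwise, consider every tile $g\notin\alpha$ at a free position that
binds to some $w\in\alpha$. Accept if, for all such $g$ and $w$, the following
holds: $\alpha$ has a tile at the position of $g$, and this tile lies on every
path of binding tiles of $\alpha$ from $\sigma$ to $w$.

Suppose that the condition fails for some $g$ and $w$. Then some such path from
$\sigma$ to $w$ avoids the position of $g$, so $g$ is producible. As
$g\notin\alpha$, the system is not directed. Suppose instead that the condition
always holds. Then no sequence of binding tiles at distinct positions, starting
in $\sigma$ and continuing at free positions, can leave $\alpha$. So $\alpha$
contains all producible tiles, and the system is directed.

The test consists of polynomially many graph reachability questions, which are
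answered in $\AC$ by repeated squaring.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Ivanov and Regnault~\cite[Theorem~1]{IR} prove that if a directed temperature~1
system has a finite terminal assembly, then its width and height are at most
$B=7|\sigma|+58|T|+30$. Let $R$ be the bounding box of the seed, enlarged by
$B+1$ in each direction, and apply Theorem~\ref{thm:main}. Accept if the
restricted system is directed and places no tile on the border of $R$.

If we accept, no producible path reaches the border, so the restricted and the
unrestricted systems have the same producible tiles. Conversely, if the
unrestricted system is directed with a finite terminal assembly, the bound $B$
keeps this assembly away from the border, and we accept.
\end{proof}

\end{document}
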